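# The Weyl bound for triple product *L*-functions in the depth and spectral aspects

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $\pi_1,\pi_2$ be fixed cuspidal automorphic representations of $\mathrm{PGL}_2$ over $\mathbb Q$. Let $\pi$ be a third one, of spectral parameter or weight $T$ and of conductor $N$ coprime to the conductors of $\pi_1$ and $\pi_2$. We prove that $L(1/2,\pi_1\times\pi_2\times\pi)\ll (NT)^\epsilon NQ^{-1}T^{4/3}$, where $Q^3$ is the largest cube dividing $N$. This is the Weyl bound, in the level and the archimedean parameter simultaneously, whenever $N$ is a power of a fixed prime or an arbitrary cube. No condition is placed on the local types of $\pi$. The main new ingredient is an $L^4$ inequality of Carleson–Sjölin type on the projective line over $\mathbb Z/p^k\mathbb Z$, uniform in $p$.

## Contents

1. Introduction
2. Arithmetic and automorphic tools
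3. Proof of Theorem 1.1
4. Implications of Theorem 1.1

## 1. Introduction

An *L*-function of analytic conductor $C$ is $O(C^{1/4+\epsilon})$ at the central point by convexity. The estimate $O(C^{1/6+\epsilon})$ is called the Weyl bound, and it is known for few families. We study the central values

$$L\left(\tfrac12,\pi_1\times\pi_2\times\pi\right)$$

of degree 8, where $\pi_1,\pi_2$ are fixed and $\pi$ varies. Write $N$ for the conductor of $\pi$. Put $T=1+|t|$ if $\pi$ comes from a Maaß form of spectral parameter $t$, and let $T$ be the weight if $\pi$ comes from a holomorphic form. Then $C\asymp N^4T^8$, so the convexity bound is $(NT^2)^{1+\epsilon}$ and the Weyl bound is $(NT^2)^{2/3+\epsilon}$.

### 1.1. Overview and motivation

For fixed $N$, Bernstein–Reznikov [2] obtained the exponent $5/3$ in $T$. They also observed that sharp $L^4$ bounds for high-frequency vectors in a fixed representation would lead to the Weyl exponent $4/3$. Blomer–Jana–Nelson [3] reached this exponent using shifted convolution sums and the Kuznetsov formula. A version for general cocompact lattices is due to Adve et al. [1].

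Less is known when $N$ grows. Bounds of the form $N^{1-\delta}$ with a small $\delta>0$ were proven by Venkatesh [18] for prime $N$ and by Hu [8] in general; see also Hu–Michel–Nelson [9]. Miao–Zhang [14] obtained the Weyl bound for cubic level from a refined Petersson formula. That formula concerns levels in which each prime occurs with exponent exactly 3. To our knowledge, the Weyl bound has remained open in the depth aspect $N=p^n$, $n\to\infty$, and when $N$ and $T$ grow together.

| Aspect | Subconvexity | Weyl bound |
| --- | --- | --- |
| $T\to\infty$ | Bernstein–Reznikov [2] | Blomer–Jana–Nelson [3] |
| $N=p^3$, $p\to\infty$ | Hu [8] | Miao–Zhang [14] |
| $N=p^n$, $n\to\infty$ | Hu [8] | Corollary 1.2 |
| $N$ any cube, $NT\to\infty$ | Hu–Michel–Nelson [9] | Corollary 1.3 |

### 1.2. Statement of main result

**Theorem 1.1.** *Let $\pi_1,\pi_2,\pi$ be cuspidal automorphic representations of $\mathrm{PGL}_2(\mathbb A_{\mathbb Q})$. Assume that the conductor $N$ of $\pi$ is coprime to the conductors of $\pi_1$ and $\pi_2$. Let $Q$ be the largest integer such that $Q^3\mid N$. Then*

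$$L\left(\tfrac12,\pi_1\times\pi_2\times\pi\right)\ll_{\pi_1,\pi_2,\epsilon}(NT)^\epsilon\,\frac NQ\,T^{4/3}.\tag{1.1}$$

The number $N/Q$ is the least positive integer whose cube is divisible by $N^2$. The same quantity governs the fourth moment of Dirichlet *L*-functions along a coset in work of Petrow–Young [16]. For cubefree $N$, equation (1.1) gives no saving in the level.

### 1.3. Quantitative applications

The hypotheses of Theorem 1.1 remain in force in the following statements.

**Corollary 1.2.** *If all prime factors of $N$ lie in a fixed finite set $\mathcal P$, then*

$$L\left(\tfrac12,\pi_1\times\pi_2\times\pi\right)\ll_{\mathcal P}(NT^2)^{2/3+\epsilon}.$$

For cubes, there is no dependence on the primes.

**Corollary 1.3.** *If $N$ is a cube, then $L(1/2,\pi_1\times\pi_2\times\pi)\ll(NT^2)^{2/3+\epsilon}$. If $N$ is cubefull, then $L(1/2,\pi_1\times\pi_2\times\pi)\ll N^{4/5+\epsilon}T^{4/3+\epsilon}$.*

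The case $\pi_1=\pi_2$ concerns $\mathrm{GL}_3\times\mathrm{GL}_2$.

**Corollary 1.4.** *If $N$ is a cube or a power of a fixed prime, then*

$$L\left(\tfrac12,\mathrm{Ad}\,\pi_1\times\pi\right)L\left(\tfrac12,\pi\right)\ll(NT^2)^{2/3+\epsilon}.$$

### 1.4. Sketch of the argument

Ignore the real place, and take a newform of level $N$. We show that the part of its Fourier series supported on a reduced class modulo $Q$ is automatically supported on a single class at the opposite cusp as well. This uses $Q^3\mid N$. We match these two frequencies with unit vectors $\varphi_1\in\pi_1$ and $\varphi_2\in\pi_2$, each obtained by restricting a fixed form to a progression modulo $Q$ at one cusp. An exact local computation and Ichino's formula give

$$L\left(\tfrac12,\pi_1\times\pi_2\times\pi\right)\ll N^\epsilon\frac NQ\,\langle\varphi_1\varphi_2,\varphi_1\varphi_2\rangle=N^\epsilon\frac NQ\,\big\langle|\varphi_1|^2,|\varphi_2|^2\big\rangle.$$

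As in [2, 15], the last equality is a spectral reciprocity formula written in terms of periods. Instead of expanding the dual side, we prove directly that $\|\varphi_i\|_4\ll N^\epsilon$. This reduces to an inequality for arbitrary functions on $\mathbb P^1(\mathbb Z/p^k\mathbb Z)$, whose proof needs only quadratic Gauß sums. Its counterpart at the real place is the Carleson–Sjölin theorem. Both are bounds for operators on $L^4$, so they can be composed, and this yields the hybrid estimate.

Our vectors in $\pi$ are related to the minimal vectors of Hu–Nelson–Saha [10]. For conductor $p^3$, they transform by the affine generic characters of Gross–Reeder [5].

### 1.5. Organisation of the article

Section 2 proves the inequality on the projective line and records the results that we quote. Section 3 constructs the test vectors and proves Theorem 1.1. The corollaries are deduced in Section 4.

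### 1.6. Basic notation and conventions

Implied constants may depend on $\pi_1,\pi_2$ and on a small $\epsilon>0$. We write $e(x)=e^{2\pi ix}$, $G=\mathrm{PGL}_2$, $K_p=G(\mathbb Z_p)$ and $[G]=G(\mathbb Q)\backslash G(\mathbb A)$. We put

$$n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

In $G$ we have $w^2=1$ and $wn(x)=\bar n(-x)w$.

Let $\psi$ be the standard character of $\mathbb A/\mathbb Q$, with $\psi_\infty=e$. A completion $F$ of $\mathbb Q$ carries the self-dual measure $dx$, and $d^\times y=dy/|y|$. The Haar measure on $G(F)$ is

$$dg=|y|^{-1}\,du\,d^\times y\,dx,\qquad g=n(u)a(y)wn(x),\tag{1.2}$$

so that $K_p$ has volume $1-p^{-2}$.

## 2. Arithmetic and automorphic tools

### 2.1. Exponential sums on the projective line

We identify $b\in\mathbb Z/q\mathbb Z$ with the point $[b:1]$.

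**Proposition 2.1.** *Let $q=p^k$ with $k\geqslant1$, and let $p\nmid\alpha$. For every $f:\mathbb P^1(\mathbb Z/q\mathbb Z)\to\mathbb C$, we have*

$$\frac1{|G(\mathbb Z/q\mathbb Z)|}\sum_{\kappa\in G(\mathbb Z/q\mathbb Z)}\Big|\sum_{b\ (\mathrm{mod}\ q)}f(\kappa b)\,e\Big(\frac{\alpha b}q\Big)\Big|^4\ll(k+1)\,q\sum_z|f(z)|^4,$$

*with an absolute implied constant.*

*Proof.* **Step 1: an affine chart.** Partition $\mathbb P^1(\mathbb F_p)$ into three nonempty sets. Split $f$ according to the reduction of $z$, and split the outer sum according to the reduction of $\kappa\infty$. In each of the nine cases, one of the three sets is unused, and we move a point of it to $\infty$. We may thus assume that $f$ is supported on $\mathbb Z/q\mathbb Z$ and that $\kappa\infty=x\in\mathbb Z/q\mathbb Z$.

Such $\kappa$ have the form $\kappa b=x+a/(b+d)$ with $a$ a unit, and $d$ does not affect the absolute value of the inner sum. Since $|G(\mathbb Z/q\mathbb Z)|\asymp q^3$, it suffices to prove that

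$$\Sigma:=\sum_{x}\sideset{}{^*}\sum_{a}\Big|\sum_{z\not\equiv x\,(p)}f(z)\,e\Big(\frac{a\,\overline{z-x}}{q}\Big)\Big|^4\ll(k+1)\,q^3\sum_z|f(z)|^4.\tag{2.1}$$

We call a contribution *acceptable* if it satisfies this bound.

For $\mathbf z=(z_1,\dots,z_4)$, put $A(x)=(x-z_1)(x-z_2)$ and $B(x)=(x-z_3)(x-z_4)$. Call $x$ *admissible* if $p\nmid A(x)B(x)$. The Ramanujan sum $c_q$ is unchanged when its argument is multiplied by a unit. Hence

$$\Sigma=\sum_{\mathbf z}f(z_1)f(z_2)\overline{f(z_3)f(z_4)}\,\mathcal K(\mathbf z),\qquad \mathcal K(\mathbf z)=\sum_{x\text{ admissible}}c_q\big((AB'-A'B)(x)\big).$$

**Step 2: a counting bound.** For $0\leqslant r,s\leqslant k$, let $\mathcal Z(r,s)$ be the set of $\mathbf z$ modulo $q$ such that

$$z_1+z_2\equiv z_3+z_4\ (\mathrm{mod}\ p^r),\qquad (z_3-z_1)(z_3-z_2)\equiv0\ (\mathrm{mod}\ p^s).$$

This set is invariant under simultaneous translation, so each coordinate takes each value $|\mathcal Z(r,s)|/q$ times. The congruence $uv\equiv0\pmod{p^s}$ has at most $(s+1)p^s$ solutions. The inequality of arithmetic and geometric means therefore gives

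$$\sum_{\mathbf z\in\mathcal Z(r,s)}\prod_{i=1}^4|f(z_i)|\leqslant(k+1)\,q\,p^{2k-r-s}\sum_z|f(z)|^4.\tag{2.2}$$

**Step 3: the support of $\mathcal K$.** Let $j\leqslant k$ be maximal such that $A\equiv B\pmod{p^j}$ as polynomials. Then $\mathbf z\in\mathcal Z(j,j)$. Since $|\mathcal K|\leqslant q^2$, the terms with $j=k$ are acceptable.

If $j<k$, write $B-A=p^j\Delta$, where $\Delta$ has degree at most one and is nonzero modulo $p$. Put $m=k-j$ and $P=A\Delta'-A'\Delta$. Then

$$\mathcal K(\mathbf z)=p^j\sum_{x\text{ admissible}}c_{p^m}(P(x)),\qquad P'=-2\Delta.$$

Let $v=v_p(2)$ and suppose that $m\geqslant2v+2$. Only those $x$ with $p\mid P(x)$ contribute. For such $x$, the value $\Delta(x)$ is a unit, since otherwise $p$ would also divide $\Delta'$. Consequently

$$P(x+p^{m-1-v}t)\equiv P(x)+u\,p^{m-1}t\pmod{p^m}$$

with a unit $u$. The shift preserves $x$ modulo $p$, and averaging over $0\leqslant t<p$ shows that $\mathcal K(\mathbf z)=0$.

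If $p=2$, only $j\geqslant k-3$ remains, and equation (2.2) completes the proof. If $p$ is odd, only $j=k-1$ remains.

**Step 4: the case $p$ odd and $j=k-1$.** Let $\rho\leqslant2$ be the number of admissible roots of $P$ modulo $p$. Then

$$\mathcal K(\mathbf z)=\frac{q^2}p(\rho-1)+O\Big(\frac{q^2}{p^2}\Big).$$

The error term is acceptable by equation (2.2) with $r=s=k-1$.

Call $\mathbf z$ *exceptional* if $p$ divides $\Delta'$ or one of the values $\Delta(z_i)$. Up to permuting the coordinates, such $\mathbf z$ lie in $\mathcal Z(k,k-1)$ or $\mathcal Z(k-1,k)$. Any weight of size $O(q^2/p)$ on the exceptional quadruples is therefore acceptable.

For the other quadruples, write $\Delta\equiv d(x-r)\pmod p$. Then $P\equiv d\,(A(r)-(x-r)^2)$. Thus $P$ has

$$1+\chi\big(\Delta(z_1)\Delta(z_2)\big)$$

roots modulo $p$, where $\chi$ is the Legendre symbol. Note that $P=B\Delta'-B'\Delta$ as well. It follows that $z_1$ or $z_2$ is a root exactly when $z_1\equiv z_2$, and that $z_3$ or $z_4$ is a root exactly when $z_3\equiv z_4\pmod p$.

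*Suppose that $k\geqslant2$.* If $z_1\equiv z_2\pmod p$, then all four $z_i$ are congruent and $\rho=1$. Otherwise, after possibly exchanging $z_3$ and $z_4$, we have

$$z_3=z_1+t_1q/p,\qquad z_4=z_2+t_2q/p,\qquad \rho-1=\chi(-t_1t_2).$$

Put $f^*(z)=\sum_{t\,(\mathrm{mod}\ p)}\chi(t)f(z+tq/p)$. The evaluation of the Gauß sum gives $\sum|f^*|^2\leqslant p\sum|f|^2$. After restoring the exceptional quadruples, the remaining contribution is at most

$$\frac{2q^2}p\Big(\sum_z|f(z)f^*(z)|\Big)^2\leqslant2q^2\Big(\sum_z|f(z)|^2\Big)^2\leqslant2q^3\sum_z|f(z)|^4.$$

*Suppose that $k=1$.* The quadruples with $z_1=z_2$ or $z_3=z_4$ form a translation-invariant set of size $O(p^3)$, so a weight $O(p)$ on them is acceptable. On the other nonexceptional quadruples,

$$\rho-1=\chi(z_1-z_3)\chi(z_3-z_2)\chi(z_2-z_4)\chi(z_4-z_1).$$

Restoring all omitted quadruples leaves $p\operatorname{tr}\big((DM\bar DM)^2\big)$, where $D=\operatorname{diag}(f)$ and $M=(\chi(z-z'))_{z,z'}$. The operator norm of $M$ is $\sqrt p$. Hölder's inequality for Schatten norms bounds this term by $p^3\sum|f|^4$, which proves equation (2.1). $\square$

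### 2.2. Oscillatory integrals

We use Hörmander's form of the theorem of Carleson–Sjölin [4].

**Theorem 2.2** ([7, Theorem 1.2]). *Let $U\subset\mathbb R^2$ and $Z\subset\mathbb R$ be compact. Let $\Psi(u,z)$ be smooth and real near $U\times Z$, and assume that the Jacobian of $(\Psi_z,\Psi_{zz})$ with respect to $u$ does not vanish there. Then, for $R\geqslant1$,*

$$\Big\|\int_Ze(R\Psi(\cdot,z))f(z)\,dz\Big\|_{L^4(U)}\ll_{\Psi,U,Z,\epsilon}R^{-1/2+\epsilon}\|f\|_{L^4(Z)}.$$

The cited result is an $L^r\to L^s$ bound of size $R^{-2/s}$ for $s>4$ and $3/s+1/r=1$. The version above follows by Hölder's inequality.

### 2.3. Kirillov models and newvectors

Let $\tau$ be a local component of a cuspidal representation of $G(\mathbb A)$. We identify its smooth vectors with functions on $F^\times$, so that

$$(n(x)a(t)V)(y)=\psi(xy)V(ty),\qquad\langle V,V'\rangle=\int V\overline{V'}\,d^\times y.$$

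This model contains $C_c^\infty(F^\times)$.

By the Kim–Sarnak bound $7/64$ [12], both $V(y)$ and the matrix coefficients along $a(y)$ are $O(|y|^{3/8})$ as $y\to0$. For $F=\mathbb R$, let $\mathcal S_d$ be the Sobolev norm of order $d$. By [15, Proposition 3.2.3], for each $A$ there is a $d$ such that

$$V(y)\ll_A\mathcal S_d(V)\,|y|^{3/8}(1+|y|)^{-A},\tag{2.3}$$

uniformly in $\tau$. For a fixed discrete series of weight $\ell$, the exponent $3/8$ may be replaced by $\ell/2-1/8$ in all these bounds.

For $F=\mathbb R$, put $\lambda=1/4+t^2$ or $\lambda=\frac\ell2(1-\frac\ell2)$, according to the type of $\tau$. The Casimir equation shows that the generator $X$ of $\bar n(x)$ acts by

$$XV=\frac i{2\pi}\Big(\frac\lambda y+y\frac{d^2}{dy^2}\Big)V.\tag{2.4}$$

For $F=\mathbb Q_p$, let $\tau$ have conductor $p^n$, and let $V^0$ be its newvector with $V^0(1)=1$. It is supported on $\mathbb Z_p$, has norm $\asymp1$ and is fixed by the Hecke congruence subgroup $K_0(p^n)$. We need the following standard facts; see [17].

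- If $n=0$, then $V^0(p^j)=\lambda_\tau(p^j)p^{-j/2}$, where $\lambda_\tau$ denotes the Hecke eigenvalues.
- If $n=1$, then $V^0(p^j)=(\pm p^{-1})^j$.
- If $n\geqslant2$, then $V^0=\mathbf 1_{\mathbb Z_p^\times}$.
- In all cases, the Atkin–Lehner relation $wV^0=\pm a(p^n)V^0$ holds.

### 2.4. Ichino's formula

Write $\pi_3=\pi$. For local vectors $v_i\in\pi_{i,v}$, define

$$I_v(v_1,v_2,v_3)=\int_{G(\mathbb Q_v)}\prod_{i=1}^3\langle gv_i,v_i\rangle\,dg.$$

**Theorem 2.3** (Ichino [11]). *Let $S$ be a finite set of places containing $\infty$ and all ramified primes. Let $\varphi_i=\otimes_vv_{i,v}\in\pi_i$ be nonzero, smooth and spherical outside $S$. Then*

$$\frac{\big|\int_{[G]}\varphi_1\varphi_2\varphi_3\big|^2}{\prod_i\|\varphi_i\|_2^2}=c_S\,\frac{L^S(1/2,\pi_1\times\pi_2\times\pi_3)}{\prod_iL^S(1,\mathrm{Ad}\,\pi_i)}\prod_{v\in S}\frac{I_v(v_{1,v},v_{2,v},v_{3,v})}{\prod_i\|v_{i,v}\|^2},$$

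*where $c_S\asymp1$.*

We take the smallest possible $S$. Each omitted finite Euler factor is $\asymp1$, because $3\cdot7/64<1/2$. Moreover, $L(1,\mathrm{Ad}\,\pi)\ll(NT)^\epsilon$ by [13]. Hölder's inequality now gives

$$\left|L\left(\tfrac12,\pi_1\times\pi_2\times\pi\right)\right|\prod_{v\in S}\frac{|I_v|}{\prod_i\|v_{i,v}\|^2}\ll(NT)^\epsilon\,\frac{\|\varphi_1\|_4^2\,\|\varphi_2\|_4^2}{\|\varphi_1\|_2^2\,\|\varphi_2\|_2^2}.\tag{2.5}$$

## 3. Proof of Theorem 1.1

### 3.1. Fourth moments of unipotent averages

Fix a real function $\eta\in C_c^\infty((-1/2,1/2))$ with $\eta(0)=1$, and let $\hat\eta$ be its Fourier transform. For $q=p^k$, $\alpha\in\mathbb Z_p^\times$ and $R\geqslant1$, define operators at $p$ and at $\infty$ by

$$\mathcal E_{q,\alpha}=q^{-1/2}\sum_{b=0}^{q-1}\psi_p\Big(-\frac{\alpha b}q\Big)\,n\Big(\frac bq\Big),\qquad \mathcal E_R^\infty=R^{-1/2}\int_{\mathbb R}\hat\eta\Big(\frac bR\Big)e(-b)\,n(b)\,db.$$

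They act on functions on $[G]$ by right translation. In the Kirillov model, $\mathcal E_{q,\alpha}$ sends the spherical vector to $q^{1/2}\mathbf 1_{\alpha+q\mathbb Z_p}$. The operator $\mathcal E^\infty_R$ is multiplication by $R^{1/2}\eta(R(y-1))$.

**Lemma 3.1.** *If $\varphi\in L^4([G])$ is right $K_p$-invariant, then $\|\mathcal E_{q,\alpha}\varphi\|_4\ll(k+1)^{1/4}\|\varphi\|_4$.*

*Proof.* The cosets in $K_pa(q)K_p/K_p$ correspond $K_p$-equivariantly to the points $z\in\mathbb P^1(\mathbb Z/q\mathbb Z)$. Choose representatives $m_z$, with $m_b=a(q)n(b/q)$, and put $f_g(z)=\varphi(gm_z)$. For $\kappa\in K_p$, we have

$$(\mathcal E_{q,\alpha}\varphi)(g\kappa a(q))=q^{-1/2}\sum_{b\ (\mathrm{mod}\ q)}f_g(\kappa b)\,e(\alpha b/q).$$

Average the fourth power over $\kappa$ using Proposition 2.1, and then integrate over $g\in[G]$. The claim follows from the right invariance of the measure. $\square$

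**Lemma 3.2.** *If $\varphi$ is smooth, then $\|\mathcal E^\infty_R\varphi\|_4\ll R^\epsilon\sum_D\|D\varphi\|_4$. Here $D$ runs over the monomials of degree at most $4$ in a basis of the Lie algebra of $G(\mathbb R)$.*

*Proof.* By a partition of unity and right translation by $n(jR)$, $j\in\mathbb Z$, we may replace $\hat\eta$ by a smooth function $\omega$ supported on $[-1,1]$. The pieces are summable because $\hat\eta$ is a Schwartz function. Call the resulting average $\Phi$.

Let $U=[-1/10,1/10]\times[1,2]$. For $(c,t)\in U$ and $|z|\leqslant3$, put

$$\Psi(c,t,z)=\frac z{t(1-cz)},\qquad h(c,t,z)=a\big((1-cz)^2\big)\,\bar n\Big(\frac{c(1-cz)}R\Big)\,a(t).$$

The map $z\mapsto\Psi$ is increasing and its range contains $[-1,1]$. Matrix multiplication gives

$$\bar n(c/R)\,a(t)\,n(R\Psi)=n(Rz)\,h(c,t,z).$$

Let $\xi$ be a nonzero smooth function supported in the interior of $U$. The substitution $b=R\Psi$ yields

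$$\xi(c,t)\,\Phi\big(g\bar n(c/R)a(t)\big)=R^{1/2}\int_{-3}^3e(-R\Psi)\,H_g(c,t,z)\,dz,\tag{3.1}$$

where $H_g=\xi\,\omega(\Psi)\,\Psi_z\,\varphi(gn(Rz)h)$.

Expand $H_g=\sum_{\mathbf m\in\mathbb Z^2}H_{g,\mathbf m}(z)e(m_1c+m_2t)$. The derivatives of $h$ are bounded independently of $R$. Integration by parts and invariance of the measure therefore show that

$$\Big(\int_{[G]}\int_{-3}^3|H_{g,\mathbf m}(z)|^4\,dz\,dg\Big)^{1/4}\ll(1+|\mathbf m|)^{-4}\sum_D\|D\varphi\|_4.$$

We have $\Psi_z=t^{-1}(1-cz)^{-2}$ and $\Psi_{zz}/\Psi_z=2c/(1-cz)$. The second expression is independent of $t$ and has nonzero derivative in $c$, while the first has nonzero derivative in $t$. Thus Theorem 2.2 applies to each $\mathbf m$. Taking the $L^4([G]\times U)$ norm of equation (3.1) and summing over $\mathbf m$ proves the lemma. $\square$

### 3.2. Unfolding the local integral

Order $\pi_1,\pi_2$ so that $\pi_{1,\infty}$ is a discrete series only if $\pi_{2,\infty}$ is a discrete series of at least the same weight. Let $v=\infty$ or $v\mid N$, and drop $v$ from the notation.

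The representation $\pi_1$ embeds in the space $I(\mu)$ of smooth functions satisfying

$$f(n(x)a(y)g)=\mu(y)|y|^{1/2}f(g),\qquad|\mu|=|\cdot|^\sigma.$$

Here either $0\leqslant\sigma\leqslant7/64$, or $\pi_1$ has weight $\ell$ and $\sigma=(\ell-1)/2$. Put $\mu'=\bar\mu^{-1}$. For $\nu\in\{\mu,\mu'\}$, $V\in\pi_2$ and $V'\in\pi_3$, define

$$Z_\nu(V,V')=\int_{F^\times}V(y)V'(-y)\,\nu(y)|y|^{-1/2}\,d^\times y.$$

By Section 2.3 and our ordering, the decay exponents of $\pi_2$ and $\pi_3$ have sum greater than $1/2+\sigma$. Hence this integral converges absolutely.

The next lemma is a variant of [15, Lemma 3.4.2].

**Lemma 3.3.** *Let $V_1\in C_c^\infty(F^\times)\subset\pi_1$, $V_2\in\pi_2$ and $V_3\in\pi_3$. Put*

$$F_\nu(x)=\int_F\nu(y)|y|^{-1/2}V_1(y)\psi(xy)\,dy,\qquad\Lambda_\nu=\int_FF_\nu(x)\,Z_\nu\big(\bar n(-x)V_2,\bar n(-x)V_3\big)\,dx.$$

*Then $I(V_1,wV_2,wV_3)=\Lambda_\mu\overline{\Lambda_{\mu'}}$.*

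*Proof.* By the Jacquet integral, the Kirillov function of $f\in\pi_1\subset I(\mu)$ is

$$\mu^{-1}(y)|y|^{1/2}\int_Ff(wn(x))\psi(-xy)\,dx,$$

where the Fourier transform is taken in $L^2(F)$. Let $f$ correspond to $V_1$. Then $f(wn(x))=F_\mu(x)$, and Parseval's formula gives

$$\langle gV_1,V_1\rangle=\int_Ff(wn(x')g)\,\overline{F_{\mu'}(x')}\,dx'.$$

With absolute values inserted, this integral is bounded by a multiple of the spherical function of parameter $\sigma$. The decay noted above therefore allows us to interchange it with the integral defining $I$.

Substitute $wn(x')g=n(u)a(y)wn(x)$ and use equation (1.2). With $W_i=\bar n(-x)V_i$ and $W_i'=\bar n(-x')V_i$, we obtain

$$I=\iint F_\mu(x)\overline{F_{\mu'}(x')}\int\mu(y)|y|^{-1/2}\int\prod_{i=2,3}\langle n(u)a(y)W_i,W_i'\rangle\,du\,d^\times y\,dx\,dx'.$$

By Parseval's formula again, the integral over $u$ equals

$$\int W_2(ty)W_3(-ty)\,\overline{W_2'(t)W_3'(-t)}\,|t|^{-1}\,d^\times t.$$

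After the substitution $y\mapsto y/t$, the integrals over $y$ and $t$ become $Z_\mu(W_2,W_3)\overline{Z_{\mu'}(W_2',W_3')}$. $\square$

### 3.3. The primes dividing $Q$

Let $p^n\,\|\,N$ with $k=\lfloor n/3\rfloor\geqslant1$, and put $q=p^k$.

**Lemma 3.4.** *There are $\alpha\in\mathbb Z_p^\times$ and $\beta\in p^{-n}\mathbb Z_p^\times$ such that $V_3=q^{1/2}\mathbf 1_{-\alpha+q\mathbb Z_p}\in\pi_p$ satisfies*

$$\bar n(-x)V_3=\psi(-\beta x)V_3\qquad(x\in p^{n-k}\mathbb Z_p).$$

*Proof.* Consider

$$J=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}:a,d\in1+p^k\mathbb Z_p,\ b\in p^{-k}\mathbb Z_p,\ c\in p^{n-k}\mathbb Z_p\right\}.$$

Since $n-2k\geqslant k$, this is a group. The map sending a matrix to $(b\bmod\mathbb Z_p,\ c\bmod p^n\mathbb Z_p)$ is a homomorphism onto a finite abelian group. Its kernel $J_0$ lies in $K_0(p^n)$. The newvector $V^0=\mathbf 1_{\mathbb Z_p^\times}$ is therefore a sum of eigenvectors of $J/J_0$.

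Choose a nonzero component $V$. There are $\alpha\in\mathbb Z_p$ and $\beta\in p^{-n}\mathbb Z_p$ such that $n(b)V=\psi(-\alpha b)V$ and $\bar n(-x)V=\psi(-\beta x)V$ whenever these matrices lie in $J$. The two corresponding projections commute on $J_0$-fixed vectors, so neither annihilates $V^0$.

The first projection restricts $V^0$ to $-\alpha+p^k\mathbb Z_p$, so $\alpha$ is a unit. The second restricts $wV^0=\pm\mathbf 1_{p^{-n}\mathbb Z_p^\times}$ to $-\beta+p^{k-n}\mathbb Z_p$, so $|\beta|=p^n$.

Finally, $V$ is supported on $-\alpha(1+q\mathbb Z_p)$ and is invariant under $a(1+q\mathbb Z_p)\subset J_0$. It is thus a multiple of $V_3$. $\square$

With these $\alpha$ and $\beta$, choose

$$V_1=q^{1/2}\mathbf 1_{\beta(1+q\mathbb Z_p)}=a(\beta^{-1})\mathcal E_{q,1}V_1^0,\qquad V_2=q^{1/2}\mathbf 1_{\alpha+q\mathbb Z_p}=\mathcal E_{q,\alpha}V_2^0,$$

where $V_1^0,V_2^0$ are the spherical vectors. All three $V_i$ have norm one.

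**Proposition 3.5.** *We have $I_p(V_1,wV_2,wV_3)=p^{k-n}$.*

*Proof.* If $b\in p^{-k}\mathbb Z_p$ and $x\in p^{2k}\mathbb Z_p$, then $n(-b)\bar n(x)n(b)\in K_p$. As $n-k\geqslant2k$, the vector $V_2$ is fixed by $\bar n(p^{n-k}\mathbb Z_p)$. The character $\nu$ is unramified, so $Z_\nu(V_2,V_3)=1$ and

$$F_\nu(x)=\nu(\beta)\,p^{(k-n)/2}\cdot p^{n-k}\psi(\beta x)\mathbf 1_{p^{n-k}\mathbb Z_p}(x).$$

Lemma 3.4 gives $\Lambda_\nu=\nu(\beta)p^{(k-n)/2}$. Since $\mu\overline{\mu'}=1$, the claim follows from Lemma 3.3. $\square$

### 3.4. The other primes dividing $N$

Let $p^n\,\|\,N$ with $n\in\{1,2\}$. Here we need only an estimate of convexity strength, of the kind computed in [8]. Put $\beta=p^{-n}$ and

$$V_1=\mathbf 1_{\beta\mathbb Z_p^\times},\qquad V_2=V_2^0,\qquad V_3=V^0.$$

The Hecke recursion gives

$$\mathbf 1_{\mathbb Z_p^\times}=\big(1-\lambda_{\pi_1}(p)p^{-1/2}a(p^{-1})+p^{-1}a(p^{-2})\big)V_1^0.$$

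Thus $V_1$ is a combination of three translates of $V_1^0$ with bounded coefficients.

**Lemma 3.6.** *We have $|I_p(V_1,wV_2,wV_3)|\asymp p^{-n}$.*

*Proof.* In this case

$$F_\nu=\nu(\beta)p^{-n/2}\big(p^n\mathbf 1_{p^n\mathbb Z_p}-p^{n-1}\mathbf 1_{p^{n-1}\mathbb Z_p}\big).$$

Hence $\Lambda_\nu=\nu(\beta)p^{-n/2}Z_\nu(V_2,V_3-V_3^\flat)$, where $V_3^\flat$ is the average of $V_3$ over $\bar n(p^{n-1}\mathbb Z_p)$.

If $n=2$, then $wV_3$ is supported on $|y|=p^2$, so $V_3^\flat=0$. Also $Z_\nu(V_2,V_3)=1-1/p$.

If $n=1$, then $pV_3^\flat+wV_3$ is $K_p$-invariant and therefore zero. On $\mathbb Z_p$ we have $wV_3=\pm p^{-1}V_3$. It follows that

$$Z_\nu(V_2,V_3-V_3^\flat)=(1\pm p^{-2})\Big(1-\frac1p\Big)\sum_{j\geqslant0}\lambda_{\pi_2}(p^j)\Big(\pm\frac{\nu(p)}p\Big)^j.$$

The sum is an Euler factor with parameters of size at most $p^{-25/32}$, so its modulus is $\asymp1$. Now apply Lemma 3.3. $\square$

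### 3.5. The real place

Let $\lambda$ be the parameter of $\pi_\infty$ in equation (2.4), so that $1+|\lambda|\asymp T^2$. Put

$$R=|\lambda|^{1/3-\epsilon},\qquad R_1=|\lambda|^{1/3-3\epsilon},\qquad\beta=-\frac\lambda{4\pi^2}.$$

For large $|\lambda|$, we imitate Section 3.3 and choose

$$V_1(y)=R_1^{1/2}\eta\big(R_1(y/\beta-1)\big),\qquad V_2(y)=R^{1/2}\eta(R(y-1)),\qquad V_3(y)=V_2(-y).$$

These vectors have norms $\asymp1$. For $i=1,2$, fix $V_i^0\in C_c^\infty(\mathbb R^\times)\subset\pi_{i,\infty}$ equal to $1$ on $[1/2,3/2]$. Then

$$V_1=a(\beta^{-1})\mathcal E^\infty_{R_1}V_1^0,\qquad V_2=\mathcal E^\infty_RV_2^0.$$

**Proposition 3.7.** *There is $\lambda_0=\lambda_0(\pi_1,\pi_2,\epsilon)$ such that $|I_\infty(V_1,wV_2,wV_3)|\asymp|\lambda|^{-2/3-3\epsilon}$ whenever $|\lambda|>\lambda_0$.*

*Proof.* Write $Z(x)=Z_\nu(\bar n(-x)V_2,\bar n(-x)V_3)$. By equation (2.3) and the remark following it, there is a fixed $d$ such that

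$$Z_\nu(V,V')\ll\mathcal S_d(V)\,\mathcal S_d(V').\tag{3.2}$$

In particular, $Z(x)\ll(|\lambda|(1+|x|))^{O(1)}$ for all $x$. We claim that, as $|\lambda|\to\infty$,

$$Z(x)=e(-\beta x)\big(\|\eta\|_2^2+o(1)\big)\quad\text{uniformly for }|x|\leqslant|\lambda|^{-2/3-2\epsilon}.\tag{3.3}$$

On the support of $V_3$ we have $y=-1+O(1/R)$. Equation (2.4) gives

$$\|(X-2\pi i\beta)V_3\|\ll|\lambda|/R+R^2\ll|\lambda|/R.$$

By unitarity, for $x$ as in equation (3.3),

$$\|\bar n(-x)V_3-e(-\beta x)V_3\|\ll|x\lambda|/R\leqslant|\lambda|^{-\epsilon}.\tag{3.4}$$

Since $\pi_2$ is fixed, equation (2.4) also gives $\mathcal S_r(X^jV_2)\ll_{r,j}R^{2r+2j}$ for all $r,j\geqslant0$. Moreover, $|x|R^2\leqslant|\lambda|^{-4\epsilon}$. Taylor's formula to order $A$ therefore yields

$$\bar n(-x)V_2=V_2+U_x+U_x',\qquad\|U_x\|\ll_A|\lambda|^{-4\epsilon},\qquad\mathcal S_d(U_x')\ll_AR^{2d}|\lambda|^{-4\epsilon A},$$

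where $U_x$ is supported on $[1/2,3/2]$.

For large $A$, the contribution of $U_x'$ to $Z(x)$ is $o(1)$ by equation (3.2). For $V$ supported on $[1/2,3/2]$, the Cauchy–Schwarz inequality gives $Z_\nu(V,V')\ll\|V\|\|V'\|$. Together with equation (3.4), this shows that $Z(x)=e(-\beta x)Z_\nu(V_2,V_3)+o(1)$. Since $Z_\nu(V_2,V_3)=\|\eta\|_2^2+O(1/R)$, equation (3.3) follows.

Next, a change of variables gives

$$F_\nu(x)=\nu(\beta)\Big(\frac{R_1}{|\beta|}\Big)^{1/2}e(\beta x)\,\frac{|\beta|}{R_1}\,\omega_\nu\Big(\frac{\beta x}{R_1}\Big),$$

where

$$\omega_\nu(t)=\int\eta(u)\,\frac{\nu(1+u/R_1)}{(1+u/R_1)^{1/2}}\,e(ut)\,du.$$

The functions $\omega_\nu$ lie in a bounded subset of the Schwartz space and have integral $\eta(0)=1$. Outside the range of equation (3.3), we have $|\beta x|/R_1\gg|\lambda|^\epsilon$, so that region contributes negligibly to $\Lambda_\nu$. We conclude that

$$\Lambda_\nu=\nu(\beta)\,(R_1/|\beta|)^{1/2}\big(\|\eta\|_2^2+o(1)\big).$$

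Lemma 3.3 completes the proof. $\square$

### 3.6. Endgame: assembling the local vectors

We may assume that the central value is nonzero. Let $S_0$ consist of the primes at which $\pi_1$ or $\pi_2$ ramifies, together with $\infty$ if $|\lambda|\leqslant\lambda_0$.

**Lemma 3.8.** *For $v\in S_0$, there are smooth unit vectors with $|I_v(v_1,v_2,v_3)|\gg1$, where $v_1,v_2$ lie in finite sets independent of $\pi$.*

*Proof.* The representation $\pi_v$ lies either in a compact family of irreducible representations $I(\mu)$ with $\sigma\leqslant7/64$, or in a finite set of discrete series at $v=\infty$.

In the first case, repeat the proof of Lemma 3.3 with $\pi_v$ as the induced representation, pairing a section of $I(\mu)$ with an independent section of $I(\mu')$. Take both sections to be nonnegative bumps near $x=0$ on the cell $wn(x)$, and take the other two Kirillov functions to be narrow bumps near $1$ and $-1$. Both factors $\Lambda$ are then nonzero. By polarisation and density, $I_v$ is nonzero on some triple of $K$-finite vectors. Such a value varies contin
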